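\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hmargin=2.5cm,vmargin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{claim}[equation]{Claim}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bn}{\mathbf n}
\newcommand{\cF}{\mathcal F}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\eqdef}{\overset{\rm def}{=}}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\capa}{Cap}

\title[Conditional fluctuations in the perturbed lattice]{Conditional fluctuations for Gaussian perturbations of the lattice $\bZ^d$: the capacity law}
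\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $W$ be the point process obtained by displacing the points of $\bZ^d$, $d\ge3$, by independent Gaussian vectors. Peres and Sly found a critical variance above which the number of points in a bounded set is not determined by the points outside it. We describe the whole of this phase. Given the points outside a large set $RK$, the number of points inside obeys a local central limit theorem with variance of order $R^{d-2}$. For all but countably many values of the parameter, this variance is asymptotic to $\kappa\capa(K)R^{d-2}$, where $\capa$ is the Newtonian capacity and $\kappa>0$ does not depend on $K$. The key step is that, at every supercritical variance, deleting or inserting points changes the law of $W$ by a density with finite moments of all orders. We also identify the scaling limit of these densities as a Gaussian free field.
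\end{abstract}

\maketitle

\section{Introduction and the main results}

Let $\{\xi_n\}_{n\in\bZ^d}$ be independent Gaussian vectors in $\bR^d$ with the common density $\phi_a(x)=(a\pi)^{-d/2}e^{-|x|^2/a}$, and let
\[
W=W_a=\{w_n\mid n\in\bZ^d\},\qquad w_n=n+\xi_n .
\]
Write $\bn(A)$ for the number of points of $W$ in $A$, and put $K_R=\{Rx\mid x\in K\}$ and $N(h,R)=\sum_{w\in W}h(w/R)$. Following G\'acs and Sz\'asz \cite{GS}, Yakir \cite{Y} proved that for smooth convex bodies $K$ with non-vanishing curvature, and for $h\in L^1\cap H^1$,
\begin{equation}\label{eq:yakir}
\var\bn(K_R)\sim\sqrt{\frac a{2\pi}}\,|\partial K|\,R^{d-1},\qquad
\var N(h,R)\sim\frac a2R^{d-2}\int_{\bR^d}|\nabla h|^2 .
\end{equation}
The surface term comes from points that cross $\partial K_R$, and an observer who sees the points outside $K_R$ can account for most of it. We ask how much randomness is left. Let $\cF_R$ be the $\sigma$-algebra generated by the unlabelled set $W\setminus K_R$, and put
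\[
M_R\eqdef\E[\bn(K_R)\mid\cF_R],\qquad V_R\eqdef\var(\bn(K_R)\mid\cF_R).
\]

\subsection{Rigidity}
The process is \emph{rigid}, in the sense of Ghosh and Peres \cite{GP}, if $V_R=0$ for all bounded $K$. If $h=1$ on $K$, then $N(h,R)-\bn(K_R)$ is $\cF_R$-measurable, so that $\E V_R\le\var N(h,R)$. For $d\le2$ this leads to rigidity for every $a$; see Holroyd and Soo \cite{HS}. From now on $d\ge3$. Then \eqref{eq:yakir} only gives
\begin{equation}\label{eq:linear}
\limsup_{R\to\infty}\frac{\E V_R}{R^{d-2}}\le\frac a2\capa(K),\qquad
\capa(K)\eqdef\inf\Big\{\int|\nabla h|^2 : h\in C_c^\infty,\ h=1\text{ near }K\Big\}.
\end{equation}
A matching lower bound cannot be read off from \eqref{eq:yakir}, since it has to hold against all non-linear predictions. In fact it fails for small $a$. Peres and Sly \cite{PS} proved that
\[
a_c\eqdef\inf\{a>0\mid W_a\text{ is not rigid}\}
\]
satisfies $0<a_c<\infty$. Thus $W$ has a phase transition which is invisible in \eqref{eq:yakir}. Our results concern the entire range $a>a_c$.

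\subsection{Conditional fluctuations of the number of points}
Call a compact set $K$ \emph{regular} if its interior is non-empty and has the same capacity as $K$. Convex bodies and closures of bounded Lipschitz domains are regular.

\begin{theorem}[Capacity law]\label{thm:cap}
Let $d\ge3$. There is a non-decreasing function $\kappa$ on $(a_c,\infty)$, with $0<\kappa(a)<a/2$ and $\kappa(a)\sim a/2$ as $a\to\infty$, such that the following holds for every $a>a_c$ and every regular compact set $K$.
\begin{enumerate}
\item[(i)] We have
\[
\kappa(a-)\capa(K)\le\liminf_{R\to\infty}\frac{\E V_R}{R^{d-2}}\le\limsup_{R\to\infty}\frac{\E V_R}{R^{d-2}}\le\kappa(a)\capa(K).
\]
\item[(ii)] If $\kappa(a-)=\kappa(a)$, and hence for all but countably many $a>a_c$,
\[
\frac{V_R}{R^{d-2}}\longrightarrow\kappa(a)\capa(K)\qquad\text{in }L^1 .
\]
\item[(iii)] In probability, $V_R\to\infty$ and
\[
\sup_{j\in\bZ}\Big|\sqrt{V_R}\;\bP(\bn(K_R)=j\mid\cF_R)-\frac1{\sqrt{2\pi}}e^{-(j-M_R)^2/2V_R}\Big|\longrightarrow0 .
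\]
\end{enumerate}
\end{theorem}

So there is no intermediate phase. The conditional variance vanishes for $a<a_c$, and for every $a>a_c$ it has the largest order allowed by \eqref{eq:linear}. The constant $\kappa(a)$ is defined in \eqref{eq:kappa}. It is the variance per site that remains in the total displacement of a large cube of points, once the unlabelled points away from the boundary of the cube have been revealed.

\begin{remark*}
We do not know whether $\kappa$ has jumps, and we do not decide whether $W$ is rigid at $a=a_c$.
\end{remark*}

\subsection{Deleting and inserting points}
A \emph{modification} of $\bZ^d$ is a multiset $\Gamma$ obtained from $\bZ^d$ by removing finitely many points and adding finitely many points of $\bR^d$. Its \emph{excess} is the number of points added minus the number removed. Let $P_a^\Gamma$ be the law of the point process obtained by displacing the elements of $\Gamma$ by independent vectors with density $\phi_a$. The following result lets us work arbitrarily close to $a_c$.

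\begin{theorem}\label{thm:moments}
Let $d\ge3$ and $a>a_c$. For any two modifications $\Gamma,\Gamma'$ of $\bZ^d$, the laws $P_a^\Gamma$ and $P_a^{\Gamma'}$ are mutually absolutely continuous, and
\[
\int\Big(\frac{{\rm d}P_a^{\Gamma'}}{{\rm d}P_a^{\Gamma}}\Big)^p\dd P_a^\Gamma<\infty\qquad\text{for every }p\in\bR .
\]
\end{theorem}

In particular, the likelihood ratios of a vacancy,
\[
\ell_x\eqdef\frac{{\rm d}P_a^{\bZ^d\setminus\{x\}}}{{\rm d}P_a^{\bZ^d}}(W),\qquad x\in\bZ^d,
\]
form a stationary field with mean one and all moments finite. On large scales its covariance is the Coulomb kernel divided by $\kappa(a)$. For a real function $\mu\in C_c^\infty(\bR^d)$, let $U^\mu$ be the decaying solution of $-\Delta U^\mu=\mu$, and let $I(\mu)=\int\mu\,U^\mu=\int|\nabla U^\mu|^2$.

\begin{theorem}[Gaussian free field]\label{thm:gff}
Let $d\ge3$ and $a>a_c$, and suppose that $\kappa(a-)=\kappa(a)$. Then, for every $\mu\in C_c^\infty(\bR^d)$,
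\[
R^{-(d+2)/2}\sum_{x\in\bZ^d}\mu(x/R)(\ell_x-1)
\]
converges in distribution to a centred Gaussian with variance $I(\mu)/\kappa(a)$. The variances converge as well.
\end{theorem}

\subsection{Theorem \ref{thm:cap} and the work of Peres and Sly \cite{PS}}
Peres and Sly hide a vacancy by shifting points along a random oriented path. A second moment computation then gives $\ell_0\in L^2$ for large $a$. Their two critical values, one for rigidity and one for tolerance of deletions, are obtained by monotonicity, which gives no estimates near the transition. They conjectured that the two values agree, and this is contained in Theorem \ref{thm:moments}. What matters here is the integrability: the threshold for $\ell_0\in L^p$ is $a_c$ for every $p>1$. We are not aware of an earlier lower bound on $V_R$ that grows with $R$, for any value of $a$. See \cite{LR} for a recent survey of rigidity.

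There are related predictions in physics. Jancovici \cite{J} argued that the variance of the charge of a finite Coulomb system is proportional to its capacitance. Hauser et al.\ \cite{H} use field theory and simulations to describe a finite-time transition for diffusing particles in the plane, beyond which the trajectories can no longer be inferred. The conditional law of the labels given the points is studied by Fan, Wee and Yang \cite{FWY} in a one-dimensional model.

The proof of Theorem \ref{thm:moments} is in Section \ref{sec:moments}. Borell's reverse hypercontractivity \cite{B} gives one small negative moment for the insertion or deletion of $k$ points, with an exponent that does not depend on $k$. A log-concavity inequality of Heilmann--Lieb type \cite{HL} turns it into a moment $k$ times higher for a single point. In Section \ref{sec:removal} we deduce that the variance of \emph{any} observable controls the Dirichlet energy of the effect of removing a point. This already gives the order $R^{d-2}$. In Section \ref{sec:sharp} we find the sharp constant by superposing two labellings of the same points. That step plays the role of the decomposition of closed forms in Varadhan's non-gradient method \cite{V}, although its proof is different. Theorems \ref{thm:cap} and \ref{thm:gff} are proved in Section \ref{sec:number}.

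We write $A\lesssim B$ if $A\le CB$. The constants $c,C>0$ may depend on $d$, on the variance parameters, on exponents and on fixed sets and test functions, but never on the scales or on the observable $F$. The norm in $L^p(\bP)$ is $\|\cdot\|_p$, while $\|\cdot\|$ and $(\cdot,\cdot)$ refer to $\ell^2(\bZ^d)$.

\section{Moments of the likelihood ratios}\label{sec:moments}

We realize all values of the parameter on one probability space, by taking the processes $a\mapsto\xi_n(a)$ to be independent Brownian motions. For $b<a$, corresponding coordinates of $\xi(b)$ and $\xi(a)$ have correlation $\sqrt{b/a}$. We quote the inequalities of Nelson and Borell.

\begin{proposition}[\cite{N,B}]\label{prop:hyper}
Let $(X_i,X_i')_{i\ge1}$ be independent pairs of jointly Gaussian standard variables with correlation $\varrho\in(0,1)$. For $f\ge0$ put $Tf=\E[f(X)\mid X']$. Suppose that $\varrho^2\le(p-1)/(q-1)$. Then $\|Tf\|_q\le\|f(X)\|_p$ if $1<p<q$, and $\|Tf\|_q\ge\|f(X)\|_p$ if $q<p<1$.
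\end{proposition}

\begin{lemma}\label{lem:reverse}
Suppose that $P_b^\Gamma$ and $P_b^{\Gamma'}$ are not mutually singular. Let $a>b$ and $0<c<a/b-1$. Then there is a function $m\ge0$ such that
\[
P_a^{\Gamma'}\ge m\cdot P_a^\Gamma\qquad\text{and}\qquad\int m^{-c}\dd P_a^\Gamma<\infty .
\]
In particular, $P_a^\Gamma\ll P_a^{\Gamma'}$.
\end{lemma}

\begin{proof}
In this proof $W$ is the process built on $\Gamma$. There is a function $0\le m_0\le1$, not $P_b^\Gamma$-almost surely zero, with $P_b^{\Gamma'}\ge m_0\cdot P_b^\Gamma$. Displace every point further by an independent vector with density $\phi_{a-b}$. This gives $P_a^{\Gamma'}\ge m\cdot P_a^\Gamma$, where $m(W_a)=\E[m_0(W_b)\mid W_a]$. Choose $p\in(0,1)$ with $b/a\le(1-p)/(1+c)$. By Jensen's inequality and Proposition \ref{prop:hyper},
\[
\E\big[m(W_a)^{-c}\big]\le\E\big[\E[m_0(W_b)\mid\xi(a)]^{-c}\big]\le\|m_0(W_b)\|_p^{-c}<\infty.\qedhere
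\]
\end{proof}

Fix a ball $B$. Under $P_a^\Gamma$, the restriction of the process to $B$ has the positive Janossy density
\begin{equation}\label{eq:janossy}
Z^\Gamma(\omega)=\sum_{\sigma}\ \prod_{w\in\omega}\phi_a(w-\sigma(w))\prod_{x\in\Gamma\setminus\sigma(\omega)}\bP(x+\xi_0\notin B).
\end{equation}
Here $\omega\subset B$ is finite, and $\sigma$ runs over the injections of $\omega$ into $\Gamma$, with repeated elements of $\Gamma$ regarded as distinct. The next lemma is the classical switching argument for matchings; cf.\ \cite{HL}.

\begin{lemma}\label{lem:concave}
Let $\Gamma_i$ be obtained from $\Gamma$ by adding $i$ copies of the origin. Then $Z^{\Gamma_2}Z^{\Gamma_0}\le(Z^{\Gamma_1})^2$.
\end{lemma}

\begin{proof}
Call the two new elements $u$ and $v$. The left-hand side is a sum over pairs of injections $\sigma:\omega\to\Gamma\cup\{u,v\}$ and $\sigma':\omega\to\Gamma$. View them as matchings. In their union, the component of $u$ is a path, possibly trivial, that starts with an edge of $\sigma$. Every point of $\omega$ has an edge of each kind, so the path reaches each further element of $\Gamma_2$ by an edge of $\sigma'$. Hence it avoids $v$. Exchange $\sigma$ and $\sigma'$ along this path. We get an injection into $\Gamma\cup\{v\}$ and an injection into $\Gamma\cup\{u\}$, with the same product of weights. This map is one-to-one, because it does not change the union of the matchings.
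\end{proof}

Write $P\preceq Q$ if $P\ll Q$ and ${\rm d}P/{\rm d}Q\in L^p(Q)$ for all $p<\infty$. Equivalently, for every $\theta\in(0,1)$ there is $C_\theta$ such that $P(A)\le C_\theta Q(A)^\theta$ for all events $A$. This relation is transitive, and it is preserved by measurable maps. Two modifications with the same excess differ by moving finitely many centres, and translates of a Gaussian measure are related by $\preceq$. Therefore
\begin{equation}\label{eq:same}
P_a^\Gamma\preceq P_a^{\Gamma'}\quad\text{for every }a>0\text{, if }\Gamma\text{ and }\Gamma'\text{ have the same excess.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:moments}]
By \eqref{eq:same}, the null sets of $P_b^\Gamma$ depend only on $b$ and on the excess $j$ of $\Gamma$. Denote this measure class by $[j]_b$. Adding an independent Gaussian point is a Markov kernel that maps $[j]_b$ to $[j+1]_b$. Deleting a point $w$, chosen with probability proportional to $e^{-|w|}$, is a Markov kernel that maps $[j]_b$ to $[j-1]_b$. Hence $[i]_b=[j]_b$ implies $[i\pm1]_b=[j\pm1]_b$.

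Choose $b_0<b<a$ such that $W_{b_0}$ is not rigid. Peres and Sly \cite[Section 1]{PS} show that $W_{b_0}$ is rigid if and only if $P_{b_0}^{\bZ^d}$ and $P_{b_0}^{\bZ^d\setminus S}$ are mutually singular for all non-empty finite $S$. So $[0]_{b_0}$ and $[-k_0]_{b_0}$ are not mutually singular for some $k_0\ge1$. Lemma \ref{lem:reverse}, used in both directions, gives $[0]_b=[-k_0]_b$. It follows that
\begin{equation}\label{eq:period}
[j]_b=[j+k]_b\qquad\text{for all }j\in\bZ,\ k\in k_0\bZ .
\end{equation}

Fix $0<c<a/b-1$, an integer $j$, and a positive multiple $k$ of $k_0$. Take a modification $\Gamma_0$ with excess $j$ in which the origin has multiplicity at least $k$. For $|i|\le k$, let $\Gamma_i$ be obtained by changing this multiplicity by $i$. Write $P_i=P_a^{\Gamma_i}$, $E_i$ for its expectation, and $Z_i=Z^{\Gamma_i}$. By \eqref{eq:period} and Lemma \ref{lem:reverse}, we have $P_{\pm k}\ge m_\pm\cdot P_0$ with $E_0[m_\pm^{-c}]<\infty$. By Lemma \ref{lem:concave}, $\log Z_i$ is concave in $i$. Consequently
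\[
\Big(\frac{Z_{\pm1}}{Z_0}\Big)^k\ge\frac{Z_{\pm k}}{Z_0}\ge E_0[m_\pm\mid W\cap B].
\]
Jensen's inequality now gives
\[
E_{\pm1}\Big[\Big(\frac{Z_0}{Z_{\pm1}}\Big)^{1+ck}\Big]=E_0\Big[\Big(\frac{Z_0}{Z_{\pm1}}\Big)^{ck}\Big]\le E_0[m_\pm^{-c}],
\]
and the right-hand side does not depend on $B$. As $B\uparrow\bR^d$, the ratio $Z_0/Z_{\pm1}$ is therefore a $P_{\pm1}$-martingale bounded in $L^{1+ck}$. Hence $P_0$ has a density in $L^{1+ck}(P_{\pm1})$, and
\[
P_0(A)\le C_k\,P_{\pm1}(A)^{ck/(1+ck)}\qquad\text{for all events }A .
\]
By \eqref{eq:same}, this bound passes to any two modifications with excesses $j$ and $j\pm1$, with an arbitrarily small loss in the exponent. Since $c$ is fixed and $k$ is arbitrarily large, $P_a^\Gamma\preceq P_a^{\Gamma'}$ whenever the excesses differ by one. By transitivity this holds for all $\Gamma,\Gamma'$. The negative moments follow by exchanging $\Gamma$ and $\Gamma'$.
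\end{proof}

\section{The effect of removing a point}\label{sec:removal}

Fix $a>a_c$. A \emph{local observable} is a measurable function $F$ of a point configuration $\omega$ which, for some ball $B$, depends only on $\omega\cap B$ and is bounded by a multiple of $1+\#(\omega\cap B)$. We write $\var F$ for $\var F(W_a)$. For $b<a$, let $f_b(\omega)$ be the expectation of $F$ after the points of $\omega$ have been displaced by independent vectors with density $\phi_{a-b}$, and let $f_a=F$. Thus $f_b(W_b)=\E[F(W_a)\mid\xi(b)]$. Put
\begin{equation}\label{eq:psi}
\psi_b(x)\eqdef f_b(W_b)-f_b(W_b\setminus\{w_x\}),\qquad
\Psi(x)\eqdef\E\psi_b(x)=-\E[F(W_a)(\ell_x-1)].
\end{equation}
The function $\Psi=\Psi_F$ does not depend on $b$. Since $F$ is local, every moment of $\psi_b(x)$ decays faster than any power of $|x|$. For a function on $\bZ^d$ we denote by $\nabla$ the vector of forward differences $\nabla_i\psi(x)=\psi(x+e_i)-\psi(x)$.

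\begin{lemma}\label{lem:gradient}
Let $a_c<b<a$. There is $r>2$ such that, for all local observables $F$,
\[
\sum_{x\in\bZ^d}\|\nabla\psi_b(x)\|_r^2\lesssim\var F .
\]
\end{lemma}

\begin{proof}
For $t<a$, the function $z\mapsto f_t(\omega\cup\{z\})$ is a Gaussian convolution, and so it is smooth. Let $\partial_xf_t$ be the gradient of $f_t(W_t)$ with respect to $w_x$. For $t<t'\le a$, Gaussian integration by parts gives
\[
\frac{t'-t}2\,\partial_xf_t=\E\big[f_{t'}(W_{t'})(\xi_x(t')-\xi_x(t))\mid\xi(t)\big].
\]
By Bessel's inequality, applied conditionally on $\xi(t)$,
\begin{equation}\label{eq:bessel}
\frac{t'-t}2\sum_x\|\partial_xf_t\|_2^2\le\var f_{t'}(W_{t'})-\var f_t(W_t).
\end{equation}
Take $t=(a+b)/2$, $t'=a$ and $r_1=1+t/b>2$. Since $\partial_xf_b=\E[\partial_xf_t\mid\xi(b)]$, Proposition \ref{prop:hyper} yields
\begin{equation}\label{eq:nelson}
\sum_x\|\partial_xf_b\|_{r_1}^2\le\sum_x\|\partial_xf_t\|_2^2\lesssim\var F .
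\end{equation}

From now on the parameter is $b$. Let $x,y$ be neighbours, and let $\omega=W_b\setminus\{w_x,w_y\}$. As $f_b$ does not see the labels,
\begin{equation}\label{eq:move}
\psi_b(x)-\psi_b(y)=f_b(\omega\cup\{w_x\})-f_b(\omega\cup\{w_y\}).
\end{equation}
Join $w_x$ to $w_y$ by the curve $z_\theta=c_\theta+\xi_x\cos\theta+\xi_y\sin\theta$, $0\le\theta\le\pi/2$, where $c_\theta$ moves linearly from $x$ to $y$. Its velocity has bounded moments of all orders. So, for $2<r<r_2<r_1$, H\"older's inequality gives
\[
\|\psi_b(x)-\psi_b(y)\|_r\lesssim\sup_\theta\big\|\nabla_zf_b(\omega\cup\{z\})|_{z=z_\theta}\big\|_{r_2}.
\]
The pair $(\omega,z_\theta)$ has law $P_b^{\bZ^d\setminus\{x,y\}}\otimes\phi_b(\cdot-c_\theta)$. By Theorem \ref{thm:moments}, its density with respect to the law of $(W_b\setminus\{w_x\},w_x)$ lies in every $L^p$. The bounds are uniform in $x,y,\theta$ by translation invariance. Another application of H\"older's inequality bounds the supremum by $C\|\partial_xf_b\|_{r_1}$, and \eqref{eq:nelson} finishes the proof.
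\end{proof}

\begin{corollary}\label{cor:crude}
Let $c_a$ be the largest constant such that $c_a\|\nabla\Psi_F\|^2\le\var F$ for all local observables. Then $c_a>0$ for every $a>a_c$, and $\liminf_{a\to\infty}c_a/a\ge1/2$.
\end{corollary}

\begin{proof}
Positivity follows from Lemma \ref{lem:gradient}. Next, take expectations in \eqref{eq:move} with $y=x+e_i$, and move the centre of the inserted point along the segment from $x$ to $y$. By the Cauchy--Schwarz inequality,
\[
|\nabla_i\Psi(x)|^2\le e^{2/b}(1+v_b)\,\|e_i\cdot\partial_xf_b\|_2^2 ,
\]
where $v_b$ is the variance of ${\rm d}P_b^{\bZ^d\setminus\{0,e_1\}}/{\rm d}P_b^{\bZ^d\setminus\{0\}}$ under the latter law. For $b>b_0>a_c$, this density is the conditional expectation of the density at $b_0$ given the configuration at $b$. By the Hermite expansion, conditioning a function of $\xi(b_0)$ on $\xi(b)$ multiplies its variance by at most $b_0/b$. Hence $v_b\to0$ as $b\to\infty$. Summing \eqref{eq:bessel} with $t'=t+1$ over the integers $t\in(a_c,a-1]$, we get $\var F\ge(a/2-o(a))\|\nabla\Psi\|^2$.
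\end{proof}

\section{A sharp lower bound for the variance}\label{sec:sharp}

For a large integer $L$, let
\[
\Lambda=\{0,\dots,L-1\}^d,\qquad D=[\sqrt L,\,L-1-\sqrt L]^d,\qquad O=\{w_x\mid x\in\Lambda\}\cap D .
\]
The set $O$ carries no labels. Put $X=\sum_{x\in\Lambda}\xi_x$ and $G=X-\E[X\mid O]$. By the symmetries of the cube, the covariance matrix of $G$ is scalar. We define
\begin{equation}\label{eq:kappa}
\E[G\otimes G]=\kappa_L(a)\,L^d\,{\rm Id},\qquad\kappa(a)\eqdef\liminf_{L\to\infty}\kappa_L(a).
\end{equation}
The $O$-measurable variable $\sum_{w\in O}\sin(2\pi\,e_1\cdot w)$ has variance at most $L^d$, and its covariance with $e_1\cdot X$ is $(\pi ae^{-\pi^2a}+o(1))L^d$. Therefore
\begin{equation}\label{eq:strict}
\kappa(a)\le a/2-\pi^2a^2e^{-2\pi^2a}<a/2 .
\end{equation}

This section is devoted to the following inequality. Its last term is negligible when $u$ varies slowly.

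\begin{proposition}\label{prop:sharp}
Let $a_c<b<a$ and $\delta>0$. There is $C_\delta$ such that, for all local observables $F$ and all $u\in\ell^2(\bZ^d;\bR^d)$,
\[
\kappa(b)\,|(u,\nabla\Psi_F)|\le\Big(\big(\sqrt{\kappa(b)}+\delta\big)\|u\|+C_\delta\|\nabla u\|\Big)\sqrt{\var F}.
\]
\end{proposition}

Until the end of the section, $W$, $G$ and $\kappa_L$ refer to the parameter $b$, and $f=f_b$, $\psi=\psi_b$. We fix $r>2$ from Lemma \ref{lem:gradient} and let $\rho=r/(r-1)<2$. We denote by $\tau_y$ the shift that replaces $\{\xi_n\}$ by $\{\xi_{n+y}\}$. Finally, $g$ is the Green function of $\bZ^d$, normalized by $\nabla^*\nabla g=\delta_0$. It is asymptotic at infinity to the Newtonian kernel; see \cite[Section 4.3]{LL}.

\subsection{Two labellings of the same points}
Given $O$, the family $\{w_x\}_{x\in\Lambda}$ is described by the labelling $\sigma:O\to\Lambda$, which is an injection, and by the hidden points $w_x\notin D$, $x\in\Lambda\setminus\sigma(O)$. Sample a second copy $(\sigma',w')$ from the conditional law given $O$, independently of everything else. Primes will refer to this copy.

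The union of the matchings $\sigma$ and $\sigma'$ consists of cycles, including double edges, and of paths. Each path $\gamma$ joins a site $x_\gamma\notin\sigma(O)$ to a site $x_\gamma'\notin\sigma'(O)$. A site missed by both matchings counts as a path with $x_\gamma=x'_\gamma$. The paths thus pair the hidden points of the two copies, and
\[
X-X'=\sum_\gamma v_\gamma,\qquad v_\gamma\eqdef w_{x_\gamma}-w'_{x'_\gamma}.
\]
To \emph{flip} $\gamma$ is to exchange between the two copies the edges of $\gamma$ and its two hidden points. This only permutes the factors of the joint density, so it preserves the joint law. Let $\mathcal U$ record the pair of copies up to flips, together with the vectors $\xi_n$, $n\notin\Lambda$. Given $\mathcal U$, the paths have independent uniform orientations. A flip of $\gamma$ exchanges $x_\gamma$ with $x_\gamma'$ and changes the sign of $v_\gamma$.

Define a random vector-valued charge on $\Lambda$ by $q(x_\gamma)=v_\gamma$, and $q=0$ at the other sites. Put
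\[
\bar q(x)=\E q(x),\qquad Q(x)=\E[q(x)\mid\xi]-\bar q(x),\qquad\nu(x)=\E|q(x)|^2 .
\]
Since $\E[X-X'\mid\xi]=G$, we have $\sum_x\bar q(x)=0$ and $\sum_xQ(x)=G$.

\begin{claim}\label{cl:charge}
We have
\begin{gather}
\E[Gf(W)]=\sum_{x\in\Lambda}\E\big[(\bar q(x)+Q(x))\psi(x)\big],\label{eq:flip}\\
L^{-d}\sum_{x\in\Lambda}\bar q(x)\otimes x=\kappa_L\,{\rm Id}+\mathcal O(L^{-1/4}).\label{eq:dipole}
\end{gather}
Moreover, $\sum_x\nu(x)\lesssim L^d$, and $\nu(x)\lesssim e^{-cL}$ unless $x$ is within distance $2\sqrt L$ of the boundary of $[0,L-1]^d$.
\end{claim}

\begin{proof}
The unlabelled set $W\setminus\{w_{x_\gamma}\}$ does not change when $\gamma$ is flipped. Hence $\E\sum_\gamma v_\gamma f(W\setminus\{w_{x_\gamma}\})=0$, and
\[
\E[Gf(W)]=\E\sum_\gamma v_\gamma f(W)=\E\sum_\gamma v_\gamma\psi(x_\gamma).
\]
This is \eqref{eq:flip}. By the independence of the orientations,
\[
2\,\E\sum_\gamma v_\gamma\otimes w_{x_\gamma}=\E\sum_\gamma v_\gamma\otimes v_\gamma=\E[(X-X')\otimes(X-X')]=2\kappa_LL^d\,{\rm Id}.
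\]
In particular, $\sum_x\nu(x)\lesssim L^d$. Also $\E\sum_{x\in\Lambda}|\xi_x|^2\one_{\{w_x\notin D\}}\lesssim L^{d-1/2}$. So, by the Cauchy--Schwarz inequality, replacing $w_{x_\gamma}$ by $x_\gamma$ on the left costs $\mathcal O(L^{d-1/4})$. This gives \eqref{eq:dipole}. Finally, if $x$ is farther than $2\sqrt L$ from the boundary, then $q(x)\ne0$ forces $|\xi_x|\ge\sqrt L$, while $\|q(x)\|_4\lesssim L$.
\end{proof}

\subsection{From charges to flows}
To combine \eqref{eq:flip} with Lemma \ref{lem:gradient}, we express $\psi$ through its gradient. Extend $\psi$ to $\bR^d$ by multilinear interpolation, and let $\beta$ be a smooth probability density supported in the unit ball. For $x\in\Lambda$,
\[
\psi(x)-\int\psi(Ly)\beta(y)\dd y=\int_0^L\!\!\int\Big(\frac xL-y\Big)\cdot\operatorname{grad}\psi\Big(x+t\Big(y-\frac xL\Big)\Big)\beta(y)\dd y\dd t .
\]
The partial derivatives of the interpolation are convex combinations of nearby forward differences. Split the range of $t$ at the points $s=1,2,4,\dots$, and for $t\ge1$ use $x+t(y-x/L)$ as the variable of integration. We obtain
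\begin{equation}\label{eq:sobolev}
\psi(x)=\sum_{z\in\bZ^d}\eta(z)\psi(z)+\sum_{z\in\bZ^d}k(x,z)\cdot\nabla\psi(z),\qquad k=\sum_{s\le2L\text{ dyadic}}k_s ,
\end{equation}
where the kernels are deterministic and have the following properties.
\begin{itemize}
\item The function $\eta$ is supported in $\{|z|\le CL\}$, and $0\le\eta\lesssim L^{-d}$.
\item The function $x\mapsto k_s(x,z)$ on $\Lambda$ vanishes for $|x-z|>Cs$, is bounded by $Cs^{1-d}$, and has Lipschitz constant at most $Cs^{-d}$.
\end{itemize}
Define the random matrices
\[
H(z)=\sum_{x\in\Lambda}Q(x)\otimes k(x,z),\qquad J_L=L^{-d}\sum_{z\in\bZ^d}\tau_{-z}H(z).
\]
Thus $J_L$ is the flow through the origin that is generated by the charge $Q$, averaged over the position of the cube.

\begin{claim}\label{cl:weak}
As $L\to\infty$, $J_L$ converges to zero weakly in $L^\rho(\bP)$.
\end{claim}

We first show how the proposition follows, and return to the claim afterwards.

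\begin{proof}[Proof of Proposition \ref{prop:sharp}]
We may assume that $u$ has finite support and that $\var F=1$. Then $\|\nabla\Psi\|^2\le\sum_z\|\nabla\psi(z)\|_r^2\lesssim1$ by Lemma \ref{lem:gradient}. Let
\[
\mathcal G_L=L^{-d}\sum_{y\in\bZ^d}u(y)\cdot\tau_yG .
\]
This is the average, over the $L^d$ cosets of $L\bZ^d$, of sums of independent centred variables. By convexity, $\E\mathcal G_L^2\le\kappa_L\|u\|^2$. Since $\var f(W)\le1$,
\begin{equation}\label{eq:CS}
|\E[\mathcal G_Lf(W)]|\le\sqrt{\kappa_L}\,\|u\| .
\end{equation}
On the other hand, apply \eqref{eq:flip} and \eqref{eq:sobolev} in each of the cubes $\Lambda+y$. We get $\E[\mathcal G_Lf(W)]={\sf E}_1+{\sf E}_2+{\sf E}_3$, where
\begin{align*}
{\sf E}_1&=L^{-d}\sum_{x,y}u(y)\cdot\bar q(x)\,\big(\Psi(x+y)-\Psi(y)\big),\\
{\sf E}_2&=L^{-d}\sum_{y,z}\E\big[u(y)\cdot(\tau_yH(z-y))\nabla\psi(z)\big],\\
{\sf E}_3&=\E(\zeta,\psi),\qquad\zeta=L^{-d}\sum_y(u(y)\cdot\tau_yG)\,\eta(\cdot-y).
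\end{align*}

Below, $C_L$ is a constant that may depend on $L$. A translation by $\mathcal O(L)$ changes $u$ by at most $C_L\|\nabla u\|$ in $\ell^2$. In ${\sf E}_1$, write $\Psi(x+y)-\Psi(y)$ as a sum of differences along a lattice path, and move the translations from $\nabla\Psi$ to $u$. By \eqref{eq:dipole},
\[
{\sf E}_1=\kappa_L(u,\nabla\Psi)+\mathcal O\big(L^{-1/4}\|u\|+C_L\|\nabla u\|\big).
\]
In ${\sf E}_2$ only the terms with $|z-y|\lesssim L$ are present. Replacing $u(y)$ by $u(z)$ gives
\[
{\sf E}_2=\sum_z\E\big[u(z)\cdot(\tau_zJ_L)\nabla\psi(z)\big]+\mathcal O(C_L\|\nabla u\|).
\]
For ${\sf E}_3$ we use $(\zeta,\psi)^2\le(\zeta,g*\zeta)\|\nabla\psi\|^2$. The quadratic form $(\zeta,g*\zeta)$ is convex, so the splitting into cosets gives
\[
\E(\zeta,g*\zeta)\le\kappa_L\|u\|^2(\eta,g*\eta)\lesssim L^{2-d}\|u\|^2 .
\]
Hence $|{\sf E}_3|\lesssim L^{-1/2}\|u\|$. Together with \eqref{eq:CS}, these estimates yield
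\begin{equation}\label{eq:oneL}
\Big|\kappa_L(u,\nabla\Psi)+\sum_z\E\big[u(z)\cdot(\tau_zJ_L)\nabla\psi(z)\big]\Big|\le\big(\sqrt{\kappa_L}+CL^{-1/4}\big)\|u\|+C_L\|\nabla u\| .
\end{equation}

Fix $\varepsilon>0$. There are infinitely many $L>\varepsilon^{-4}$ with $|\kappa_L-\kappa(b)|<\varepsilon$. By Claim \ref{cl:weak} and Mazur's lemma, some finite convex combination $J$ of the corresponding $J_L$ satisfies $\|J\|_\rho<\varepsilon$. This combination depends neither on $F$ nor on $u$. By H\"older's inequality,
\[
\Big|\sum_z\E\big[u(z)\cdot(\tau_zJ)\nabla\psi(z)\big]\Big|\le\|J\|_\rho\sum_z|u(z)|\,\|\nabla\psi(z)\|_r\lesssim\varepsilon\|u\| .
\]
Taking the same convex combination in \eqref{eq:oneL}, we obtain
\[
\kappa(b)|(u,\nabla\Psi)|\le\big(\sqrt{\kappa(b)+\varepsilon}+C\varepsilon\big)\|u\|+C_\varepsilon\|\nabla u\| .
\]
It remains to choose $\varepsilon$ small in terms of $\delta$.
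\end{proof}

\begin{proof}[Proof of Claim \ref{cl:weak}]
We start with one scale. Let $B$ be a ball of radius $s\ge1$, and let $\theta:\Lambda\to[-1,1]$ be $1/s$-Lipschitz and vanish outside $B$. We show that
\begin{equation}\label{eq:onescale}
\Big\|\sum_xQ(x)\theta(x)\Big\|_\rho\lesssim s^{(d-2)/2}\,\nu(B)^{1/2},\qquad\nu(B)\eqdef\sum_{x\in B\cap\Lambda}\nu(x).
\end{equation}
Extend $\theta$ to a $C/s$-Lipschitz function on $\bR^d$, supported in the concentric ball of radius $2s$. Put
\[
T=\sum_{x\in\Lambda}\one_{\{w_x\in D\}}\big(\theta(w_x)-\theta(x)\big),\qquad
\mathcal N=\sum_\gamma\big(\theta(x_\gamma)-\theta(x'_\gamma)\big)^2 .
\]
The two copies share the set $O$, so $T-T'=\sum_\gamma(\theta(x_\gamma)-\theta(x_\gamma'))$. Hence $\mathcal N=\E[(T-T')^2\mid\mathcal U]$. The variable $T$ is a sum of independent terms, and $T'$ has the same law. By the Marcinkiewicz--Zygmund inequality, for every $p\ge2$,
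\begin{equation}\label{eq:fewpaths}
\|\mathcal N^{1/2}\|_p^2\le4\|T-\E T\|_p^2\lesssim\sum_x\|\theta(w_x)-\theta(x)\|_p^2\lesssim s^{d-2}.
\end{equation}
Let $\mathcal M$ be the sum of $|v_\gamma|^2$ over the paths with an endpoint in $B$. By symmetry, $\E\mathcal M\le2\nu(B)$. Now
\[
2\sum_xq(x)\theta(x)=\sum_\gamma v_\gamma\big(\theta(x_\gamma)-\theta(x_\gamma')\big)+\sum_\gamma v_\gamma\big(\theta(x_\gamma)+\theta(x_\gamma')\big).
\]
The first sum is at most $(\mathcal M\mathcal N)^{1/2}$ in absolute value. As $\rho<2$, H\"older's inequality and \eqref{eq:fewpaths} bound its $L^\rho$-norm by $Cs^{(d-2)/2}\nu(B)^{1/2}$. Given $\mathcal U$, the terms of the second sum are independent and symmetric, so its $L^2$-norm is at most $2(\E\mathcal M)^{1/2}$. Passing from $q$ to $Q$ at most doubles the norm. This proves \eqref{eq:onescale}.

Next we show that $J_L$ is bounded in $L^\rho$. Apply \eqref{eq:onescale} to the coordinates of $c\,s^{d-1}k_s(\cdot,z)$ and to the ball $B(z,Cs)$. This gives
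\[
\|J_L\|_\rho\lesssim L^{-d}\sum_s\sum_zs^{-d/2}\,\nu(B(z,Cs))^{1/2}.
\]
By Claim \ref{cl:charge}, $\sum_z\nu(B(z,Cs))\lesssim s^dL^d$. Moreover, up to an error $\mathcal O(e^{-cL})$, we may keep only those $z$ that lie within $Cs+2\sqrt L$ of the boundary of the cube. Their number is at most $CL^{d-1}(s+\sqrt L)$. By the Cauchy--Schwarz inequality,
\[
\|J_L\|_\rho\lesssim\sum_{s\le2L\text{ dyadic}}\Big(\frac{s+\sqrt L}L\Big)^{1/2}\lesssim1 .
\]

Since $\E J_L=0$, it remains to check that $\E[J_LY]\to0$ for every bounded centred variable $Y$ that depends on finitely many of the $\xi_n$. We have
\[
\E[J_LY]=L^{-d}\sum_{x\in\Lambda}\E\Big[Q(x)\otimes\sum_zk(x,z)\,\tau_zY\Big].
\]
The variables $\tau_zY$ have a finite range of dependence, and $|k(x,z)|\lesssim(1+|x-z|)^{1-d}$. As $d\ge3$, the inner sum is bounded in $L^2(\bP)$, uniformly in $x$ and $L$. Using Claim \ref{cl:charge} once more, we get
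\[
|\E[J_LY]|\le C_YL^{-d}\sum_x\nu(x)^{1/2}\lesssim C_YL^{-1/4}.\qedhere
\]
\end{proof}

\section{Number of points in large sets}\label{sec:number}

We return to the parameter $a>a_c$, and put
\[
\kappa_*\eqdef\max\Big\{c_a,\ \sup_{a_c<b<a}\kappa(b)\Big\}>0 .
\]
The estimates of the last two sections will be used in the following form.

\begin{lemma}\label{lem:lower}
Let $\mu\in C_c^\infty(\bR^d)$. As $R\to\infty$, uniformly over local observables $F$,
\[
\kappa_*\Big(\sum_{x\in\bZ^d}\mu(x/R)\Psi_F(x)\Big)^2\le\big(I(\mu)+o(1)\big)R^{d+2}\var F .
\]
\end{lemma}

\begin{proof}
Let $\mu_R=\mu(\cdot/R)$ and $u=\nabla(g*\mu_R)$. Then $(u,\nabla\Psi)=(\mu_R,\Psi)$. By Riemann sums,
\[
\|u\|^2=(\mu_R,g*\mu_R)=(I(\mu)+o(1))R^{d+2},
\]
while $\|\nabla u\|^2=\|\mu_R\|^2\lesssim R^d$. Now apply Corollary \ref{cor:crude}, or Proposition \ref{prop:sharp} with $R\to\infty$ followed by $\delta\to0$.
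\end{proof}

In the other direction, we lower the constant $a/2$ in \eqref{eq:yakir} by adding local corrections to a linear statistic.

\begin{lemma}\label{lem:upper}
Let $h\in C_c^\infty(\bR^d)$. There are centred local observables $Y_R$ with the following properties.
\begin{enumerate}
\item[(a)] $Y_R-N(h,R)$ depends only on the points within distance $o(R)$ of $R\cdot\operatorname{supp}\nabla h$.
\item[(b)] $R^{1-d/2}Y_R$ converges in distribution to a centred Gaussian with variance $\kappa(a)\int|\nabla h|^2$, and the variances converge.
\item[(c)] $\Psi_{Y_R}(x)=h(x/R)+o(1)$, uniformly in $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $L$ for the moment. Write $\E[X\mid O]=\chi(O)$, and let $\tilde\chi=\chi\one_{\{|\chi|\le L^d\}}$. With $p_y=R^{-1}\nabla h(y/R)$, put
\[
Y=N(h,R)-\sum_{y\in L\bZ^d}p_y\cdot\tilde\chi\big((W-y)\cap D\big),\qquad
Y'=\sum_{y\in L\bZ^d}p_y\cdot\tau_yG .
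\]
The vectors $\tau_yG$, $y\in L\bZ^d$, are i.i.d. So $R^{1-d/2}Y'$ is asymptotically Gaussian, and its variance tends to $\kappa_L(a)\int|\nabla h|^2$. Further,
\[
Y-Y'=\Big(N(h,R)-\sum_yp_y\cdot\tau_yX\Big)+\sum_yp_y\cdot\tau_yS,\qquad S\eqdef\chi(O)-\tilde\chi(W\cap D).
\]
The expression in brackets is a sum of independent terms, one for each site. By Taylor's formula, its variance is at most $C_LR^{d-4}$.

For the other sum, note that $\bP(W\cap D\ne O)\lesssim e^{-cL}$. By Jensen's inequality, $L^{-d/2}\chi(O)$ has sub-Gaussian tails. Hence $\|S\|_2\lesssim e^{-cL}$. Let $\delta_n$ be the $L^2$-norm of the change in $S$ when $\xi_n$ is resampled. Then $\delta_n\le2\|S\|_2$ for $n\in\Lambda$, and $\delta_n\lesssim L^d\,\bP(w_n\in D)^{1/2}$ for $n\notin\Lambda$. Thus $\sum_n\delta_n\lesssim e^{-cL}$. By the Efron--Stein inequality and Young's inequality,
\[
\var\Big(\sum_yp_y\cdot\tau_yS\Big)\le\sum_n\Big(\sum_y|p_y|\delta_{n-y}\Big)^2\lesssim e^{-cL}\sum_y|p_y|^2\lesssim e^{-cL}R^{d-2}.
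\]
Finally, the removal of a point changes $Y-N(h,R)$ by at most $CL^d/R$. Let $L=L(R)$ tend to infinity slowly enough, along a sequence on which $\kappa_L(a)\to\kappa(a)$, and take $Y_R=Y-\E Y$.
\end{proof}

The last ingredient holds for every $a$ and every $R$.

\begin{lemma}\label{lem:clt}
Almost surely on $\{V_R>0\}$, the supremum in Theorem \ref{thm:cap}(iii) is at most $CV_R^{-1/2}$. The same bound holds for the Kolmogorov distance between the conditional law of $(\bn(K_R)-M_R)/\sqrt{V_R}$ and the standard Gaussian law.
\end{lemma}

\begin{proof}
First keep only the points $w_x$ with $x$ in a finite set $\Gamma$. Take a ball $B\supset K_R$, and condition on their configuration $\omega$ in $B\setminus K_R$. As in \eqref{eq:janossy}, the conditional expectation of $z^{\bn(K_R)}$ is proportional to
\[
\Pi(\lambda)=\sum_{\sigma:\,\omega\hookrightarrow\Gamma}\ \prod_{w\in\omega}\phi_a(w-\sigma(w))\prod_{x\in\Gamma\setminus\sigma(\omega)}\lambda_x,\qquad
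\lambda_x=\bP(w_x\notin B)+z\,\bP(w_x\in K_R).
\]
By the Heilmann--Lieb theorem \cite{HL}, the monomer--dimer partition function of a finite graph with non-negative edge weights does not vanish when all monomer weights have positive real part. Let the monomer weights on $\omega$ tend to zero. By Hurwitz's theorem, $\Pi(\lambda)\ne0$ whenever all $\operatorname{Re}\lambda_x>0$. Since $\Pi$ is homogeneous, the same holds for every open half-plane bounded by a line through the origin. If $z\notin(-\infty,0]$, then all our $\lambda_x$ lie in one such half-plane. So the generating function has only real zeros, and the conditional law is that of a sum of independent Bernoulli variables.

For such sums both bounds hold with an absolute constant, by the Berry--Esseen theorem and Platonov's local limit theorem; see \cite{P}. Now let $\Gamma\uparrow\bZ^d$, so that the law of the configuration in $B$ converges in total variation. Then let $B\uparrow\bR^d$ and use martingale convergence. We find that the law of $\bn(K_R)$ given $\cF_R$ is almost surely a limit, in total variation, of laws of Bernoulli sums. The variance of a Bernoulli sum is at most its mean. So along a convergent sequence the means are bounded, and hence so are the fourth moments. The means and variances therefore converge, and the bounds pass to the limit.
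\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cap}]
We begin with the upper bound. If $h=1$ near $K$, then by Lemma \ref{lem:upper}(a) the variable $Y_R-\bn(K_R)$ is $\cF_R$-measurable for large $R$. Let $h$ vary slowly with $R$ along a minimizing sequence in \eqref{eq:linear}. We obtain variables $\tilde Y_R$ such that $\tilde Y_R-R^{1-d/2}\bn(K_R)$ is $\cF_R$-measurable and
\begin{equation}\label{eq:predictor}
\tilde Y_R\to\sqrt{v_0}\,Z\ \text{ in distribution},\qquad\E\tilde Y_R^2\to v_0\eqdef\kappa(a)\capa(K),
\end{equation}
where $Z$ is a standard Gaussian. Put $\Sigma_R=R^{2-d}V_R$. Then $\Sigma_R\le\E[\tilde Y_R^2\mid\cF_R]$. So $\limsup\E\Sigma_R\le v_0$, and $\Sigma_R$ is uniformly integrable along every sequence $R\to\infty$.

We turn to the lower bound. Let $\mu$ be a smooth probability density with compact support in the interior of $K$. Let an event $A$ and a bounded variable $T$ depend only on the points in a bounded subset of $\bR^d\setminus K_R$, and put
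\[
F=\one_A\,(\bn(K_R)-T).
\]
Let $x\in R\cdot\operatorname{supp}\mu$. On the event $\{w_x\in K_R\}$ we have $F(W)-F(W\setminus\{w_x\})=\one_A$. The complementary event has probability at most $Ce^{-cR^2}$ and is independent of $W\setminus\{w_x\}$. Also $\E|F(W\setminus\{w_x\})|\le\|\ell_0\|_2\|F\|_2$. Therefore
\[
\Psi_F(x)=\bP(A)+\mathcal O\big(e^{-cR^2}(1+\|F\|_2)\big).
\]
Since $\sum_x\mu(x/R)\sim R^d$, Lemma \ref{lem:lower} gives
\[
\sqrt{\kappa_*}\;\bP(A)\le\big(\sqrt{I(\mu)}+o(1)\big)R^{1-d/2}\|F\|_2+o(1),
\]
uniformly in $A$ and $T$. By approximation in $L^2$, this remains true for every $A\in\cF_R$ and for $T=M_R$, in which case $\|F\|_2^2=\E[V_R\one_A]$. The supremum of $1/I(\mu)$ over our densities $\mu$ is the capacity of the interior of $K$ (see \cite[Chapter II]{La}), which equals $\capa(K)$. We conclude that
\begin{equation}\label{eq:lowerA}
\E[\Sigma_R\one_A]\ge\kappa_*\capa(K)\,\bP(A)^2-o(1),\qquad\text{uniformly in }A\in\cF_R .
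\end{equation}

Take for $A$ the whole space. Comparing with the upper bound, we get $\kappa_*\le\kappa(a)$ for every $a>a_c$. Hence $\kappa$ is non-decreasing, and $\kappa(a)\ge c_a$. Together with Corollary \ref{cor:crude} and \eqref{eq:strict}, this gives all the stated properties of $\kappa$. Since $\kappa_*\ge\kappa(a-)$, part (i) follows as well.

Next, take $A=\{\Sigma_R\le\varepsilon\}$ in \eqref{eq:lowerA}. This gives $\limsup\bP(\Sigma_R\le\varepsilon)\lesssim\varepsilon$. So $V_R\to\infty$ in probability, and Lemma \ref{lem:clt} yields part (iii).

It remains to prove (ii). By Lemma \ref{lem:clt}, the conditional law of $\tilde Y_R$ given $\cF_R$ is, with probability tending to one, within Kolmogorov distance $o(1)$ of a Gaussian law with variance $\Sigma_R$. Among intervals of a given length, the centred one has the largest Gaussian measure. Hence, for $v>v_0$ and $t>0$,
\[
\bP(|\tilde Y_R|>t)\ge\bP(\Sigma_R\ge v)\,\bP(\sqrt v\,|Z|>t)-o(1).
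\]
Let $R\to\infty$, use \eqref{eq:predictor}, and then let $t\to\infty$. We get $\bP(\Sigma_R\ge v)\to0$. By uniform integrability, $\E(\Sigma_R-v_0)_+\to0$. If $\kappa(a-)=\kappa(a)$, then also $\E\Sigma_R\to v_0$ by (i), and so $\E|\Sigma_R-v_0|\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gff}]
Denote the normalized sum in the theorem by $\mathcal L_R$, and write $\kappa=\kappa(a)$. Under our assumption, $\kappa_*=\kappa$. By \eqref{eq:psi}, for every local observable $F$,
\[
\E[F\mathcal L_R]=-R^{-(d+2)/2}\sum_x\mu(x/R)\Psi_F(x).
\]
Local observables are dense among the square integrable functions of $W$. So Lemma \ref{lem:lower} gives $\E\mathcal L_R^2\le I(\mu)/\kappa+o(1)$. Now let $h\in C_c^\infty(\bR^d)$, and let $Y_R$ be given by Lemma \ref{lem:upper}. By part (c) of that lemma, $R^{1-d/2}\,\E[Y_R\mathcal L_R]\to-\int\mu h$. Therefore
\[
\limsup_{R\to\infty}\E\big(\kappa\mathcal L_R+R^{1-d/2}Y_R\big)^2\le\kappa\Big(I(\mu)-2\int\mu h+\int|\nabla h|^2\Big)=\kappa\int|\nabla(h-U^\mu)|^2 .
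\]
The right-hand side is arbitrarily small for a suitable $h$, and then $\int|\nabla h|^2$ is close to $I(\mu)$. By Lemma \ref{lem:upper}(b), $\kappa\mathcal L_R$ converges in distribution to a centred Gaussian with variance $\kappa I(\mu)$, and the variances converge.
\end{proof}

\end{document}
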